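\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{re}[thm]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
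\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Orth}{O}

\begin{document}
\title{Noetherianity of polynomial functors on categories with diagonals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\textit{We prove that a polynomial functor on any category with diagonals is topologically Noetherian when it and its differences satisfy two linear conditions. For functors with finitely generated values, topological Noetherianity in turn implies the two conditions. This extends Draisma's theorem from vector spaces to free modules over every finitely generated commutative ring, in all characteristics. We deduce that the spaces in Draisma's theorem are already Noetherian up to an abelian group, and that the space of infinite matrices over any field of characteristic $p$ is Noetherian up to conjugation by $\SL_\infty(\FF_p)$.}
\end{abstract}
\maketitle

Let $K$ be a field and let a group or monoid $G$ act linearly on a $K$-vector space $M$. The dual $M^*$ is an inverse limit of finite-dimensional spaces, and it carries the Zariski topology defined by the polynomial ring $\Sym(M)$. One calls $M^*$ \emph{$G$-Noetherian} when its $G$-stable closed subsets satisfy the descending chain condition. Which actions have this property?\bigskip

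The central case is that of tensors. When $G$ acts on $E$, a \emph{tensor space} of $E$ is the dual of a subquotient of a finite direct sum of tensor powers of $E$. Draisma \cite{Dr} proved that, over an infinite field, all tensor spaces of the standard representation of $\GL_\infty$ are Noetherian. There are versions of this theorem over base rings \cite{BDD}, over finite fields \cite{BDR}, for the other classical groups \cite{ES} and for infinite powers of tensor spaces \cite{CDDEF,Da}. Bik \cite{Bik} proved Noetherianity for coadjoint representations of diagonal limits of classical groups. He asked for a class of Noetherian functors that accounts for such examples and produces new ones. In all of these results, $G$ contains classical groups of unbounded rank over the ground field. The infinite symmetric group, for example, is too small even for matrices.\bigskip

Here we isolate what makes polynomial functors Noetherian: a weak way of adding morphisms, together with two finiteness conditions on modules. Classical groups play no role, and far less symmetry turns out to suffice. For example, consider the commutative monoid of banded Toeplitz matrices
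$$
\begin{pmatrix}a_0&a_1&a_2&\cdots\\&a_0&a_1&\ddots\\&&a_0&\ddots\\&&&\ddots\end{pmatrix},\qquad a_i\in\ZZ,\quad a_i=0\mbox{ for }i\gg0,
$$
and let it act on $\NN\times\dots\times\NN$ arrays by the same matrix in each of the $d$ directions. We prove that $K^{\NN^d}$ is Noetherian up to this monoid, for every $d$ and every field $K$. The proof does not use Draisma's theorem, so it also gives a short new proof of that theorem.

\subsection*{Notation and conventions}
We fix a commutative Noetherian ring $k$. Algebras are commutative unless we say otherwise. The characteristic exponent of a domain is its characteristic if this is positive, and $1$ otherwise. We use two standard facts. \emph{Generic freeness} \cite[Theorem 14.4]{Ei}: if $B$ is a Noetherian domain and $M$ is a finitely generated module over a finitely generated $B$-algebra, then $M[1/b]$ is free over $B[1/b]$ for some non-zero $b\in B$. \emph{Lazard's theorem} \cite{La}: every flat module is a filtered colimit of free modules of finite rank.

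\section{The main results}

Let $\cC$ be an essentially small category with a zero object $0$ and finite coproducts $U\vee V$. Morphisms $u\colon U\to\Omega$ and $v\colon V\to\Omega$ combine to a morphism $(u,v)\colon U\vee V\to\Omega$.

\begin{de}
We say that $\cC$ has \emph{diagonals} if every object $V$ admits a morphism $\delta_V\colon V\to V\vee V$ with $(\id,0)\circ\delta_V=(0,\id)\circ\delta_V=\id$.
\end{de}

We fix such morphisms and put $w+v=(w,v)\circ\delta_V$ for $w,v\colon V\to\Omega$. Then $v+0=0+v=v$. This addition need not be associative, commutative or natural in $V$.

\begin{exs}
The following categories have diagonals.
\begin{itemize}
\item[(a)] Every additive category.
\item[(b)] The finitely generated free groups, free monoids or free Lie algebras. The diagonal sends each generator to the product or sum of its two copies.
\end{itemize}
\end{exs}

By a \emph{functor} we mean a covariant functor $P$ from $\cC$ to $k$-modules. Its \emph{elements} are the elements of the modules $P(V)$, and we abbreviate $P(\varphi)(x)$ to $\varphi x$. For a $k$-algebra $B$, we regard $P_B=B\otimes_kP$ as a functor to $B$-modules. The \emph{shift} and the \emph{difference} of $P$ along an object $U$ are the functors
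$$
\Sh_UP(V)=P(U\vee V),\qquad \Delta_UP(V)=\ker\big(P(0,\id)\colon P(U\vee V)\to P(V)\big).
$$
Since $\Sh_UP=P\oplus\Delta_UP$, the operation $\Delta_U$ is exact and commutes with base change.

We say that $P$ has degree $\leq-1$ if $P=0$, and degree $\leq d$ if every $\Delta_UP$ has degree $\leq d-1$. A functor of finite degree is called \emph{polynomial}. This is the notion of Eilenberg and Mac Lane \cite{EM}; see \cite{HPV} for non-additive categories. Subquotients, finite direct sums and tensor products of polynomial functors are polynomial.

\begin{de}
An \emph{ideal} of $\Sym(P)$ is a family of ideals $\fa(V)\subseteq\Sym_k(P(V))$ that is stable under all morphisms of $\cC$. It is \emph{radical} if every $\fa(V)$ is. We call $P$ \emph{topologically Noetherian} if the radical ideals of $\Sym(P)$ satisfy the ascending chain condition.
\end{de}

Equivalently, every radical ideal is the radical of a finitely generated ideal.

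\begin{de}
We call $P$ \emph{linearly Noetherian} if the following conditions hold.
\begin{itemize}
\item[(N)] For every $k$-algebra $L$ that is a field, the subfunctors of $P_L$ satisfy the ascending chain condition.
\item[(F)] For every finitely generated $k$-algebra $B$ that is a domain and every quotient $M$ of $P_B$, there is a non-zero $b\in B$ such that $M(V)[1/b]$ is flat over $B$ for all $V$.
\end{itemize}
\end{de}

Condition (F) is the analogue for functors of the generic flatness studied by Artin, Small and Zhang \cite{ASZ}. We say that a class $\cP$ of functors is \emph{closed under differences} if, for all $P\in\cP$ and all $U$, every finite set of elements of $\Delta_UP$ lies in a subfunctor isomorphic to a member of $\cP$. The class of all finitely generated polynomial functors is an example.

\begin{main}
Let $\cC$ be a category with diagonals and let $\cP$ be a class of polynomial functors that is closed under differences.
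\begin{itemize}
\item[(a)] If all members of $\cP$ are linearly Noetherian, then all members of $\cP$ are topologically Noetherian.
\item[(b)] The converse holds when the values of the members of $\cP$ are finitely generated $k$-modules.
\end{itemize}
\end{main}

In the simplest case, the linear conditions hold automatically.

\begin{thm}\label{thm_one}
Suppose that $\cC$ has diagonals and that every object is a finite coproduct of copies of one object. Then every polynomial functor whose values are finitely generated $k$-modules is topologically Noetherian.
\end{thm}

Take for $\cC$ the finite-dimensional vector spaces over a field $k$. After dualizing, Theorem~\ref{thm_one} gives Draisma's theorem \cite{Dr} when $k$ is infinite. When $k$ is finite, it gives the chain condition that is equivalent to the tensor restriction theorem of Blatter, Draisma and Rupniewski \cite{BDR}.

In the next theorem, the individual rings $\Sym(P(V))$ are usually not Noetherian. This distinguishes it from \cite{BDD}, where the values of the functor are finitely generated over the base ring.

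\begin{thm}\label{thm_ring}
Let $R$ be a localization of a finitely generated commutative ring. Then every finitely generated polynomial functor $P$ on the free $R$-modules of finite rank is topologically Noetherian. If $k$ is a field, then the inverse limit of the spaces $P(R^n)^*$ is $\GL_\infty(R)$-Noetherian.
\end{thm}

Already the free module of rank one gives the following.

\begin{cor}\label{cor_abelian}
Let $R$ be as in Theorem~\ref{thm_ring} and let $K$ be any field. Then every tensor space of $K\otimes_\ZZ R$ is Noetherian up to the multiplicative monoid of $R$. If $R$ is an infinite field, the same holds for the abelian group $R^\times$.
\end{cor}

The Toeplitz example is the case $R=\ZZ[t]$. If $R=F(t)$, where $F$ is the prime field of $K$, then $K\otimes_\ZZ R$ has countably infinite dimension. So one countable abelian group makes all the spaces in Draisma's theorem Noetherian.

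\begin{cor}\label{cor_borel}
Let $K$ be infinite and let $d\in\NN$. Then the inverse limit $K^{\NN^d}$ of the spaces $(K^n)^{\otimes d}$ is Noetherian up to the group of upper triangular matrices in $\GL_\infty(K)$.
\end{cor}

The Main Theorem also applies to noncommutative algebras, such as Weyl algebras and enveloping algebras of finite-dimensional Lie algebras.

\begin{thm}\label{thm_nc}
Let $K$ have characteristic zero. Let $R$ be an associative $K$-algebra with an exhaustive filtration $R_0\subseteq R_1\subseteq\cdots$ whose associated graded algebra is commutative and finitely generated. Then every tensor space of a finitely generated left $R$-module is Noetherian up to the multiplicative monoid of $R$.
\end{thm}

Finally, in positive characteristic, the classical groups of \cite{ES} can be replaced by locally finite groups.

\begin{thm}\label{thm_finite}
Let $F$ be a finite subfield of a field $K$. Let $G$ be $\Sp_\infty(F)$ or the split group $\Orth_\infty(F)$, and let $E$ be its standard representation over $K$. Alternatively, let $G=\SL_\infty(F)$ act on $E=K^\infty\oplus K^\infty$ by $(g,g^{-T})$. Then every tensor space of $E$ is $G$-Noetherian.
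\end{thm}

In particular, the space of $\NN\times\NN$ matrices over a field $K$ of characteristic $p$ is Noetherian up to conjugation by $\SL_\infty(\FF_p)$. For infinite $K$ and the group $\SL_\infty(K)$, see \cite{Bik,ES}.

\begin{re}\label{re_sharp}
The following examples mark the limits of the Main Theorem.
\begin{itemize}
\item[(a)] Diagonals are needed. Let $\cC$ be the category of finite pointed sets, and let $P(V)$ have a basis $x_{ij}$ indexed by the pairs of non-base points of $V$. This functor has degree $2$, and the proof of Theorem~\ref{thm_one} verifies the linear conditions. For $m<n$, all images of $x_{12}x_{23}\cdots x_{m1}$ vanish at the adjacency matrix of a directed $n$-cycle, whereas $x_{12}x_{23}\cdots x_{n1}$ does not. So $P$ is not topologically Noetherian.
\item[(b)] A chain condition on subfunctors does not suffice. Keeler, Rogalski and Stafford \cite[Theorem 1.1 and Proposition 1.2]{KRS} construct a connected graded Noetherian algebra $R$, a finitely generated domain $B$ and a finitely generated graded $R\otimes B$-module that is not generically flat. Graded $R$-modules are the linear functors on graded free modules of finite rank. So some finitely generated graded free $R$-module is a Noetherian functor of degree $1$, with finite-dimensional values, that violates (F). By Proposition~\ref{prop_converse}, it is not topologically Noetherian.
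\item[(c)] The conclusion does not extend to all ideals, by Ganapathy's example in characteristic two \cite{Ga}.
\end{itemize}
\end{re}

\section{Structure of the proof}

We prove part (a) of the Main Theorem by induction on the degree. As in \cite{Dr}, shifting produces the functors of lower degree. Draisma's proof removes one simple constituent at a time, which requires finite length. We instead treat all equations at once, in three steps.

\subsection{Passing to a limit point}
An infinite ascending chain of radical ideals gives equations $f_1,f_2,\dots$ and points $\theta_1,\theta_2,\dots$ such that $\theta_n$ satisfies $f_1,\dots,f_{n-1}$ but not $f_n$. Their ultraproduct $\theta$ satisfies all of the $f_n$. The use of ultraproducts for polynomials of bounded degree follows Erman, Sam and Snowden \cite{ESS}.

\subsection{Finding the equations of the limit point}
We view the coordinates of $\theta$ as functions on sets of morphisms. The diagonals let us translate these functions, and their finite differences generate an algebra $D$. Proposition~\ref{prop_relations} shows that the leading forms of the relations over $D$ are generated by powers of linear forms with \emph{constant} coefficients. By (N), finitely many of them suffice.

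This proposition is a variant of the Kolchin--Ostrowski theorem \cite{Ko}, and its proof is the torsor argument of Picard--Vessiot theory; compare \cite{Ta}. The idea of expressing a polynomial in terms of its finite differences also appears in \cite{KL}.

\subsection{Returning to the sequence}
The finitely many relations involve a finitely generated ring of constants and one functor of lower degree. Condition (F) shows that they imply all other relations after a single constant is inverted. With the induction hypothesis, it follows that almost every $\theta_n$ satisfies all equations of $\theta$. This is a contradiction.

\section{Relations over an algebra of differences}

Let $L$ be a perfect field of characteristic exponent $p$. In this section, unmarked tensor products are over $L$. Let $\cO$ be a non-zero $L$-algebra and let $\Sigma$ be a set of $L$-algebra endomorphisms of $\cO$. Call an element \emph{unipotent} if, for some $n$, it is killed by every product of $n$ operators $\sigma-1$ with $\sigma\in\Sigma$. The identity
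$$
(\sigma-1)(fg)=(\sigma-1)f\cdot g+f\cdot(\sigma-1)g+(\sigma-1)f\cdot(\sigma-1)g
$$
shows by induction that the unipotent elements form a subalgebra.

For an ideal $I$ of a graded ring, $\ini(I)$ denotes the ideal spanned by the leading forms, that is, the top-degree parts, of the elements of $I$.

\begin{prop}\label{prop_relations}
Let $D\subseteq\cO$ be a $\Sigma$-stable subalgebra, let $E$ be an $L$-vector space and let $\rho\colon E\to\cO$ be linear. Assume that
\begin{itemize}
\item[(1)] the elements of $\cO$ fixed by $\Sigma$ are those of $L$;
\item[(2)] all elements of $D$ and of $\rho(E)$ are unipotent; and
\item[(3)] $(\sigma-1)\rho(E)\subseteq D$ for all $\sigma\in\Sigma$.
\end{itemize}
Put $S=\Sym(E)$, grade $D\otimes S$ by the degree in $S$, and let $I$ be the kernel of the induced map $D\otimes S\to\cO$. Then $\ini(I)=D\otimes J$ for an ideal $J$ of $S$ that is generated by elements $x^q$, with $x\in E$ and $q$ a power of $p$.
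\end{prop}
\begin{proof}
Let $C$ be the image of $D\otimes S$. It is $\Sigma$-stable and consists of unipotent elements. We use the following fact twice.
\begin{itemize}
\item[(*)] Let $C'$ be $C$ or $D$, let $Y$ be an $L$-vector space, and let $Z\subseteq C'\otimes Y$ be a $C'$-submodule that is stable under all $\sigma\otimes1$. Then $Z=C'\otimes(Z\cap Y)$.
\end{itemize}
To prove (*), divide by $Z\cap Y$ to reduce to the case $Z\cap Y=0$. If $z\in Z$ is non-zero, apply to it a longest product of operators $\sigma-1$ that does not kill it. The result is a non-zero fixed element of $Z$. By (1), it lies in $Y$, which is a contradiction.\bigskip

\emph{Step 1: the leading forms have constant coefficients.}
Extend $\sigma$ from $D$ to $D\otimes S$ by $x\mapsto x+(\sigma-1)\rho(x)$ for $x\in E$. The map to $C$ is then equivariant, so $I$ is stable. On top-degree parts, the extension acts as $\sigma\otimes1$. So (*) gives $\ini(I)=D\otimes J$ for a homogeneous ideal $J\subsetneq S$.

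Let $H$ be a graded complement of $J$ in $S$. Then $D\otimes S_{\leq m}=I_{\leq m}\oplus(D\otimes H_{\leq m})$ for all $m$. Tensoring these decompositions with $C$ over $D$ shows that the ideal $I_C$ of $C\otimes S$ generated by $I$ satisfies $\ini(I_C)=C\otimes J$. Note that $(C\otimes S)/I_C=C\otimes_DC$.\bigskip

\emph{Step 2: the ideal $J$ is a coideal.}
Consider the ring homomorphism
$$
\psi\colon C\otimes S\to C\otimes_DC,\qquad c\mapsto c\otimes1,\qquad x\mapsto1\otimes\rho(x)-\rho(x)\otimes1.
$$
It is the automorphism $x\mapsto x-\rho(x)$ of $C\otimes S$ followed by reduction modulo $I_C$. So $\psi$ is surjective and $\ini(\ker\psi)=C\otimes J$. By (3), the elements $\psi(x)$ are fixed by $\sigma\otimes\sigma$. Hence $\ker\psi$ is stable under $\sigma\otimes1$. By (*), we have $\ker\psi=C\otimes J'$ for an ideal $J'$ of $S$, and $\ini(J')=J$.

Applying the isomorphism $C\otimes S/J'\cong C\otimes_DC$ twice gives
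$$
C\otimes S/J'\otimes S/J'\cong C\otimes_DC\otimes_DC.
$$
Write $\rho_i(x)$ for $\rho(x)$ placed in the $i$th factor on the right. The two copies of $x\in E$ on the left correspond to $\rho_2(x)-\rho_1(x)$ and $\rho_3(x)-\rho_2(x)$. Their sum corresponds to $\rho_3(x)-\rho_1(x)$, and this substitution kills $J'$. So the graded homomorphism $\mu\colon S\to S\otimes S$ with $\mu(x)=x\otimes1+1\otimes x$ maps $J'$ into $J'\otimes S+S\otimes J'$.

Choose a basis of $J'$ whose leading forms are a basis of $J$, and complete it by a homogeneous basis of $H$. The product basis of $S\otimes S$ has linearly independent leading forms, so $\ini(J'\otimes S+S\otimes J')=J\otimes S+S\otimes J$. Therefore
\begin{equation}\label{eq_coideal}
\mu(J)\subseteq J\otimes S+S\otimes J.
\end{equation}

\emph{Step 3: generators of $J$.}
For the powers $q$ of $p$, the sets $N_q=\{x\in E\mid x^q\in J\}$ form an ascending chain of subspaces. Let $J''\subseteq J$ be the ideal generated by all $x^q$ with $x\in N_q$. Choose a basis $(x_j)$ of $E$ that contains a basis of each $N_q$. In these variables, $J''$ is a monomial ideal.

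Suppose that $J''\neq J$. Choose a homogeneous $f\in J\setminus J''$ of minimal degree $m$, with no monomial in $J''$. Then $m>0$. By \eqref{eq_coideal} and minimality, we have $\mu(f)=f\otimes1+1\otimes f$ in $S/J''\otimes S/J''$. As $x^\alpha$ runs over the monomials of $f$ and $x^\beta$ over the divisors of $x^\alpha$, the elements $x^\beta\otimes x^{\alpha-\beta}$ are linearly independent in that ring. So $\binom{\alpha}{\beta}=0$ in $L$ whenever $\beta\neq0,\alpha$. This forces $x^\alpha=x_j^m$ for some $j$, with $m$ a power of $p$. Since $L$ is perfect, $f=x^m$ for some $x\in E$. But then $x\in N_m$ and $f\in J''$, which is a contradiction.
\end{proof}

Ideals of this shape behave well in families.

\begin{lm}\label{lm_flat}
Let $B$ be a domain of characteristic exponent $p$, let $q_1\leq\dots\leq q_s$ be powers of $p$, and let $N_1\subseteq\dots\subseteq N_s\subseteq E$ be $B$-modules. If $E$ and all $E/N_i$ are flat, then
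$$
\Sym_B(E)/(x^{q_i}\mid 1\leq i\leq s,\ x\in N_i)
$$
is flat over $B$.
\end{lm}
\begin{proof}
Put $N_0=0$ and $N_{s+1}=E$. Let $H_j$ be the quotient of $\Sym_B(N_j)$ by the relations with $i\leq j$. We prove by induction that $H_j$ is flat, starting from $H_0=B$.

The module $N_j/N_{j-1}$ is the kernel of a surjection of flat modules, so it is flat. Write it as a filtered colimit of modules $B^n$. Pulling back the extension $N_j$ writes $N_j$ as a filtered colimit of modules $N_{j-1}\oplus B^n$, along maps that are the identity on $N_{j-1}$. Taking $q_j$th powers is additive and $q_j\geq q_{j-1}$. So $H_j$ is a filtered colimit of algebras
$$
H_{j-1}[y_1,\dots,y_n]/(y_1^{q_j},\dots,y_n^{q_j}),
$$
where there are no relations if $j=s+1$. These algebras are free over $H_{j-1}$.
\end{proof}

\section{The proof of the Main Theorem}

In this section, unmarked tensor products are over $k$.

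\subsection{From linear to topological Noetherianity}
Assume that all members of $\cP$ are linearly Noetherian. We prove the following statement by induction on $d$. Part (a) of the Main Theorem is the case $B_0=k$.

\begin{prop}\label{prop_induction}
Let $P\in\cP$ have degree $\leq d$ and let $B_0$ be a finitely generated $k$-algebra. Then the radical ideals of $B_0\otimes\Sym(P)$ satisfy the ascending chain condition.
\end{prop}

For $d=-1$, this follows from Hilbert's basis theorem. Let $d\geq0$, and suppose that $\fa_1\subsetneq\fa_2\subsetneq\cdots$ are radical ideals. Choose objects $\Omega_n$ and elements $f_n\in\fa_{n+1}(\Omega_n)\setminus\fa_n(\Omega_n)$. Since $\fa_n(\Omega_n)$ is radical, there is a $k$-algebra homomorphism
$$
\tau_n\colon B_0\otimes\Sym(P(\Omega_n))\to L_n
$$
to an algebraically closed field that kills $\fa_n(\Omega_n)$ but not $f_n$.

Let $\cO_n(V)$ be the algebra of all maps $\Hom(V,\Omega_n)\to L_n$. It is reduced and covariant in $V$. The formula $\theta_n(f)(v)=\tau_n(vf)$ defines a natural algebra homomorphism $\theta_n\colon B_0\otimes\Sym(P)\to\cO_n$, and
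\begin{equation}\label{eq_bad}
\theta_n(f_1)=\dots=\theta_n(f_{n-1})=0,\qquad\theta_n(f_n)\neq0.
\end{equation}

Fix a non-principal ultrafilter on $\NN$. A statement holds for \emph{almost all} $n$ if it holds on a member of this ultrafilter. Let $L$, $H(V)$ and $\cO(V)$ be the ultraproducts of the fields $L_n$, the sets $\Hom(V,\Omega_n)$ and the algebras $\cO_n(V)$. Then $L$ is algebraically closed, and evaluation embeds $\cO(V)$ in the algebra of maps $H(V)\to L$. The $\theta_n$ induce
$$
\theta\colon B_0\otimes\Sym(P)\to\cO.
$$
We have $\theta(B_0)\subseteq L$ and $\theta(f_i)=0$ for all $i$. We will contradict \eqref{eq_bad} by proving that
\begin{equation}\label{eq_goal}
\ker\theta\subseteq\ker\theta_n\quad\mbox{for almost all }n.
\end{equation}

For $u=(u_n)_n\in H(U)$, define natural linear maps
$$
\theta_{n,u}\colon\Sh_UP\to\cO_n,\qquad\theta_{n,u}(x)(v)=\tau_n\big((u_n,v)x\big),
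$$
and let $\theta_u\colon\Sh_UP\to\cO$ be their ultraproduct. For $U=0$, this is the restriction of $\theta$ to $P$. Let $D(V)\subseteq\cO(V)$ be the $L$-algebra generated by the sets $\theta_u(\Delta_UP(V))$, for all $U$ and $u$. Then $D$ is a subfunctor of $\cO$. For $w\in H(V)$, let $\sigma_w$ be the $L$-algebra endomorphism of $\cO(V)$ given by $(\sigma_wf)(v)=f(w+v)$.

\begin{lm}\label{lm_hyp}
For every $V$, the hypotheses of Proposition~\ref{prop_relations} hold for $D(V)\subseteq\cO(V)$, the set $\Sigma=\{\sigma_w\mid w\in H(V)\}$ and the map $P_L(V)\to\cO(V)$ induced by $\theta$.
\end{lm}
\begin{proof}
If $f$ is fixed by $\Sigma$, then $f(w)=f(w+0)=f(0)$ for all $w$. This proves (1).

Let $Q\subseteq\Sh_UP$ be a subfunctor and let $x\in Q(V)$. Let $\iota\colon V\to V\vee V$ be the second inclusion and put
$$
\partial x=Q(\delta_V)x-Q(\iota)x\in Q(V\vee V).
$$
Since $(0,\id)\circ\delta_V=\id=(0,\id)\circ\iota$, we have $\partial x\in\Delta_VQ(V)$. The projection $U\vee V\vee V'\to V'$ factors through $U\vee V'$, so $\Delta_VQ$ is a subfunctor of $\Delta_{U\vee V}P$. The definitions give
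$$
(\sigma_w-1)\,\theta_u(x)=\theta_{(u,w)}(\partial x).
$$
The right-hand side lies in $D(V)$. So $D(V)$ is $\Sigma$-stable and (3) holds. The functor $\Sh_UP$ has degree $\leq d$, and passing from $Q$ to $\Delta_VQ$ lowers the degree bound by one. So every product of $d+1$ operators $\sigma_w-1$ kills $\theta_u(x)$. This proves (2).
\end{proof}

Let $I(V)$ be the kernel of $D(V)\otimes\Sym(P(V))\to\cO(V)$. By Proposition~\ref{prop_relations},
$$
\ini(I(V))=D(V)\otimes_LJ(V),
$$
where $J(V)$ is generated by the elements $x^q$ with $x\in N_q(V)$. Here $q$ runs over the powers of the characteristic exponent of $L$, and $N_q(V)=\{x\in P_L(V)\mid x^q\in J(V)\}$.

Morphisms of $\cC$ preserve $I$ and the grading, so they preserve $J$. Hence the $N_q$ form an ascending chain of subfunctors of $P_L$. By (N), this chain stabilizes and its members are finitely generated. So there are finitely many non-zero $x_j\in P_L(V_j)$ and exponents $q_j$ such that
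\begin{equation}\label{eq_J}
J(V)=\big((\varphi x_j)^{q_j}\mid\varphi\colon V_j\to V,\ j=1,\dots,s\big)\quad\mbox{for all }V.
\end{equation}

For each $j$, choose an element of $I(V_j)$ with leading form $x_j^{q_j}$. These elements involve finitely many elements of $L$ and finitely many functions $\theta_u(y)$. By taking the coproduct of the objects $U$ that occur, we may use a single $U$ and a single $u\in H(U)$. The elements $y$ then lie in a subfunctor $Q\subseteq\Delta_UP$ that is isomorphic to a member of $\cP$. It has degree $\leq d-1$.

Let $B\subseteq L$ be a finitely generated $k$-subalgebra that contains $\theta(B_0)$ and the elements of $L$ that occur. The inclusion of $B$, the map $\theta_u$ and the map $\theta$ define natural homomorphisms
$$
\eta\colon B\otimes\Sym(Q)\to D,\qquad\Theta\colon B\otimes\Sym(Q)\otimes\Sym(P)\to\cO.
$$
By our choices, each $x_j$ lifts to an element of $P_B(V_j)$, which we again call $x_j$, and $\ker\Theta$ contains elements
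$$
g_j=x_j^{q_j}+(\mbox{terms of lower degree in }P),\qquad j=1,\dots,s.
$$

Define $J_B(V)\subseteq\Sym_B(P_B(V))$ by the formula \eqref{eq_J}. Apply (F) to $P_B$ itself and, for each $i$, to its quotient by the subfunctor generated by the $x_j$ with $q_j\leq q_i$. After replacing $B$ by $B[1/b]$ for one non-zero $b$, all of these functors have flat values. By Lemma~\ref{lm_flat}, the $B$-module
$$
Z(V)=\Sym_B(P_B(V))/J_B(V)
$$
is then flat for all $V$.

\begin{lm}\label{lm_generate}
The ideal $\ker\Theta$ is generated by $\ker\eta$ and $g_1,\dots,g_s$.
\end{lm}
\begin{proof}
Fix $V$ and let $A\subseteq D(V)$ be the image of $\eta$. We must show that the kernel of $A\otimes\Sym(P(V))\to\cO(V)$ is generated by the images of the elements $\varphi g_j$.

Let $f$ be an element of this kernel of degree $\leq m$, and let $f^{(m)}$ be its part of degree $m$. The image of $f$ in $D(V)\otimes\Sym(P(V))$ lies in $I(V)$. So the image of $f^{(m)}$ lies in $D(V)\otimes_LJ(V)$. In other words, $f^{(m)}$ becomes zero in $D(V)\otimes_BZ(V)$. As $Z(V)$ is flat, $f^{(m)}$ is already zero in $A\otimes_BZ(V)$.

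Hence $f^{(m)}$ is a combination of elements $(\varphi x_j)^{q_j}$ with homogeneous coefficients in $A\otimes\Sym(P(V))$. Subtracting the same combination of the elements $\varphi g_j$ from $f$ leaves an element of the kernel of degree $\leq m-1$. We conclude by induction on $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_induction}]
The algebras $D(V)$ are reduced, so $\ker\eta$ is a radical ideal of $B\otimes\Sym(Q)$. By the induction hypothesis, it is the radical of an ideal with finitely many generators $h_1,\dots,h_r$.

The $k$-algebra $B$ is finitely presented. So its inclusion in $L$ is the ultraproduct of $k$-algebra homomorphisms $\beta_n\colon B\to L_n$, defined for almost all $n$. Since $B_0$ is finitely generated, $\beta_n\circ\theta$ and $\theta_n$ agree on $B_0$ for almost all $n$. The maps $\beta_n$, $\theta_{n,u}$ and $\theta_n$ define natural homomorphisms
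$$
\Theta_n\colon B\otimes\Sym(Q)\otimes\Sym(P)\to\cO_n
$$
whose ultraproduct is $\Theta$. For almost all $n$, the map $\Theta_n$ therefore kills the finitely many elements $h_i$ and $g_j$. Its kernel is a radical ideal, so Lemma~\ref{lm_generate} gives $\ker\Theta\subseteq\ker\Theta_n$.

Finally, $\theta$ and $\theta_n$ are the compositions of $\Theta$ and $\Theta_n$ with one and the same map from $B_0\otimes\Sym(P)$. This proves \eqref{eq_goal}, and hence the proposition.
\end{proof}

\subsection{The converse}
Part (b) of the Main Theorem holds for each functor separately.

\begin{prop}\label{prop_converse}
Let $P$ be a topologically Noetherian functor whose values are finitely generated $k$-modules. Then $P$ is linearly Noetherian.
\end{prop}
\begin{proof}
Every functor $M$ splits as $M(0)\oplus\overline M$, where $\overline M(V)=\ker(M(V)\to M(0))$. Let $\iota_1,\dots,\iota_m\colon V\to V^{\vee m}$ be the inclusions. They induce an embedding $\overline M(V)^m\to M(V^{\vee m})$, with a left inverse given by the projections. Let $\fd(V,m-1)$ be the ideal of $\Sym(P)$ generated by the determinants $\det(\iota_jx_i)_{i,j}$ with $x_1,\dots,x_m\in\overline P(V)$.

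For a field $L$ and a quotient $M$ of $P_L$, let $\fa(M)$ be the kernel of $\Sym(P)\to\Sym_L(M)$. This is a radical ideal. By the embedding above, it contains $\det(\iota_jx_i)$ exactly when the $x_i$ become linearly dependent in $\overline M(V)$. So
\begin{equation}\label{eq_det}
\fd(V,r)\subseteq\fa(M)\quad\Longleftrightarrow\quad\dim_L\overline M(V)\leq r.
\end{equation}

Let $N_1\subseteq N_2\subseteq\cdots$ be subfunctors of $P_L$ and put $M_i=P_L/N_i$. For large $i$, both $\fa(M_i)$ and $\dim M_i(0)$ are independent of $i$. By \eqref{eq_det}, so is $\dim M_i(V)$, for all $V$ at once. This proves (N).

Next, let $B$ be a finitely generated domain and let $M$ be a quotient of $P_B$. Let $r(V)$ be the rank of the $B$-module $\overline M(V)$. The sum of all ideals $\fd(V,r(V))$ has the same radical as the sum over finitely many objects $V_1,\dots,V_s$. Choose a non-zero $b\in B$ such that $M(0)$ and the $\overline M(V_j)$ become free over $B[1/b]$.

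Let $\kappa$ be the residue field of a prime of $B[1/b]$. By \eqref{eq_det}, the ideal $\fa(\kappa\otimes_BM)$ contains each $\fd(V_j,r(V_j))$. Being radical, it contains every $\fd(V,r(V))$. Hence $\dim_\kappa\kappa\otimes_B\overline M(V)\leq r(V)$ for all $V$. A finitely generated module over a domain whose fibre dimensions do not exceed its rank is locally free, by Nakayama's lemma. This proves (F).
\end{proof}

\section{Checking the linear conditions}

We first record two standard properties of polynomial functors.

\begin{lm}\label{lm_cross}
Let $M$ be a functor of degree $\leq e$, where $e\geq0$.
\begin{itemize}
\item[(a)] For every object $X$ and every $n$, the module $M(X^{\vee n})$ is a direct sum of direct summands of $M(X^{\vee e})$.
\item[(b)] If $\cC$ is additive and $\varphi,\varphi_0,\dots,\varphi_e\colon U\to V$ are morphisms, then
$$
\sum_{T\subseteq\{0,\dots,e\}}(-1)^{|T|}M\Big(\varphi+\sum_{j\in T}\varphi_j\Big)=0.
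$$
\end{itemize}
\end{lm}
\begin{proof}
Sending the $j$th summand of a coproduct to zero induces an idempotent $\pi_j$ on the value of $M$ at that coproduct. These idempotents commute. The image of a product of $m$ operators $1-\pi_j$ with distinct indices is a value of an $m$-fold difference of $M$. So such a product vanishes when $m>e$.

For (a), expand $1=\prod_j(\pi_j+(1-\pi_j))$ into orthogonal idempotents. A term with $m$ factors $1-\pi_j$ has image $\Delta_X^mM(0)$, which is a direct summand of $M(X^{\vee e})$ when $m\leq e$. For (b), compose $\prod_{j=0}^e(1-\pi_j)=0$ on $M(U^{e+2})$ with the maps induced by the diagonal $U\to U^{e+2}$ and by $(\varphi_0,\dots,\varphi_e,\varphi)$.
\end{proof}

\begin{re}\label{re_test}
Suppose that all objects are finite coproducts of copies of $X$, and let $P$ have degree $\leq e$. By Lemma~\ref{lm_cross}(a), a subquotient of $P_B$ is zero, or has flat values, as soon as its value at $X^{\vee e}$ is zero, or flat. So (N) and (F) can be checked at this one object.
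\end{re}

\begin{proof}[Proof of Theorem~\ref{thm_one}]
The polynomial functors with finitely generated values form a class that is closed under differences. By Remark~\ref{re_test}, condition (N) follows from finite-dimensionality and condition (F) from generic freeness.
\end{proof}

The next lemma turns statements about functors into statements about spaces.

\begin{lm}\label{lm_spaces}
Let $k=K$ be a field.
\begin{itemize}
\item[(a)] If $P$ is topologically Noetherian, then $P(\Omega)^*$ is $\End(\Omega)$-Noetherian for every object $\Omega$.
\item[(b)] If $M^*$ is $G$-Noetherian, then so is the dual of every subquotient of $M$.
\end{itemize}
\end{lm}
\begin{proof}
The vanishing ideal of a stable closed subset of $P(\Omega)^*$ is radical and $\End(\Omega)$-stable. So it is the value at $\Omega$ of the radical of the ideal of $\Sym(P)$ that it generates. This proves (a). For (b), the dual of a quotient is a stable closed subspace of $M^*$, and the dual of a subrepresentation is the image of $M^*$ under a continuous equivariant map.
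\end{proof}

\subsection{Commutative rings}
Let $R$ be a localization of a finitely generated commutative ring $R_0$, and let $\cC$ be the category of free $R$-modules of finite rank. Here condition (N) is due to Djament and Touz\'e \cite{DT}. We give a direct argument that also yields (F).

\begin{lm}\label{lm_integral}
Define $h_1=t$ and $h_{j+1}=1+h_1\cdots h_j$ in $\ZZ[t]$. Then $\ZZ[y_1,\dots,y_e]$ is integral over the subring generated by the products $c_j=h_j(y_1)\cdots h_j(y_e)$ with $1\leq j\leq e$.
\end{lm}
\begin{proof}
Otherwise, some valuation ring of $\QQ(y_1,\dots,y_e)$ contains all $c_j$ but not all $y_i$. The $h_j$ are pairwise comaximal. So if $y_i$ lies in the valuation ring, then $h_j(y_i)$ is a non-unit for at most one $j$. There are at most $e-1$ such $y_i$, so for some $j$ all of these $h_j(y_i)$ are units. The remaining factors of $c_j$ have negative valuation, because $h_j$ is monic of positive degree. So $c_j$ has negative valuation, which is a contradiction.
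\end{proof}

\begin{prop}\label{prop_ring}
Every finitely generated polynomial functor on $\cC$ is linearly Noetherian.
\end{prop}
\begin{proof}
Conditions (N) and (F) pass to quotients and extensions, because base change is right exact and extensions of flat modules are flat. So we may assume that $P$ has degree $\leq d$ and is generated by one element of $P(U)$.

Let $\fm(V)$ be the augmentation ideal of the group algebra $k[\Hom(U,V)]$. By Lemma~\ref{lm_cross}(b), $P$ is a quotient of $k[\Hom(U,-)]/\fm^{d+1}$. Moreover, $\fm^e/\fm^{e+1}$ is a quotient of $k\otimes_\ZZ\Hom(U,-)^{\otimes e}$ by the map $\varphi_1\otimes\dots\otimes\varphi_e\mapsto\prod_i([\varphi_i]-1)$. So it suffices to treat the functors
$$
T_e(V)=k\otimes_\ZZ V^{\otimes e},
$$
where the tensor powers are over $\ZZ$. The functor $T_e$ has degree $\leq e$.

Let $\Gamma$ be the $k$-subalgebra of $k\otimes_\ZZ R_0^{\otimes e}$ generated by the elements $r^{\otimes e}$ with $r\in R_0$. Apply Lemma~\ref{lm_integral} to the $e$ copies of each generator of $R_0$. This shows that $k\otimes_\ZZ R_0^{\otimes e}$ is finite over a finitely generated subalgebra of $\Gamma$. So $\Gamma$ is itself finitely generated. The ring $k\otimes_\ZZ R^{\otimes e}$ is obtained by inverting the elements $s^{\otimes e}$, for the $s\in R_0$ that are inverted in $R$. So this ring, and hence also $T_e(R^e)$, is finite over the corresponding localization $\Gamma'$ of $\Gamma$.

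Multiplication by $r\in R$ on $R^e$ acts on $T_e(R^e)$ as $r^{\otimes e}$. So the value at $R^e$ of any subfunctor of $(T_e)_B$ is a $B\otimes_k\Gamma'$-submodule. When $B$ is a field, this ring is Noetherian, and Remark~\ref{re_test} gives (N). When $B$ is a finitely generated domain, the value at $R^e$ of a quotient is a localization of a finitely generated $B\otimes_k\Gamma$-module. That module becomes $B$-flat after inverting some $b\neq0$, and then so does its localization. Now Remark~\ref{re_test} gives (F).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ring}]
The first statement follows from the Main Theorem and Proposition~\ref{prop_ring}. For the second, let $I\subseteq\bigcup_n\Sym(P(R^n))$ be the ideal of a $\GL_\infty(R)$-stable closed subset. It suffices to show that $\varphi f\in I$ for all $f\in I\cap\Sym(P(R^n))$ and all $\varphi\colon R^n\to R^m$, since $I$ then comes from a radical ideal of $\Sym(P)$.

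The element $f$ lies in a subfunctor of $\Sym(P)$ of some finite degree $e$. Let $\varphi_0,\dots,\varphi_e$ be the inclusions of $R^n$ into disjoint blocks of coordinates beyond the first $m$. For non-empty $T$, the map $\varphi+\sum_{j\in T}\varphi_j$ is the restriction to $R^n$ of an element of $\GL_\infty(R)$. So $\varphi f\in I$ by Lemma~\ref{lm_cross}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_abelian}]
Take $k=K$ and let $P$ be a finite direct sum of functors $T_e$. Each $T_e$ is generated by the tensor product of the basis vectors of $R^e$, and $T_e(R)=(K\otimes_\ZZ R)^{\otimes e}$. So the first statement follows from Theorem~\ref{thm_ring} and Lemma~\ref{lm_spaces}.

If $R$ is an infinite field, then for every $e$ there are $r_0,\dots,r_e\in R$ with no vanishing non-empty subsum. Lemma~\ref{lm_cross}(b), with $\varphi=0$, then shows that every $R^\times$-stable ideal of $\Sym(P(R))$ is also stable under $0\in R$.
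\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_borel}]
As $K$ is infinite, the invertible upper triangular matrices of a given size are dense among all upper triangular matrices of that size. So the ideal of a stable closed subset is stable under the latter. On a polynomial, which involves only finitely many coordinates, a banded Toeplitz matrix acts in the same way as a sufficiently large truncation of it. So the ideal is stable under the Toeplitz monoid, and Corollary~\ref{cor_abelian} applies with $R=\ZZ[t]$.
\end{proof}

\subsection{Noncommutative algebras}

\begin{proof}[Proof of Theorem~\ref{thm_nc}]
Let $W$ be a finitely generated left $R$-module. Take $k=K$, let $\cC$ be the category of free right $R$-modules of finite rank, and put $P_e(V)=(V\otimes_RW)^{\otimes e}$, with tensor powers over $K$. Then $\Delta_UP_e$ is a direct sum of copies of the $P_j$ with $j<e$. So the finite direct sums of the $P_e$ form a class of polynomial functors that is closed under differences. By the Main Theorem and Lemma~\ref{lm_spaces}, it suffices to show that $P_e$ is linearly Noetherian.

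For a subquotient $M$ of $(P_e)_B$, let $M^\circ$ be the image of $\prod_{j=1}^e(1-\pi_j)$ on $M(R^e)$. The diagonal matrices act on $M^\circ$ multilinearly in their entries, so $M^\circ$ is a $B\otimes R^{\otimes e}$-module. It is a subquotient of $B\otimes P_e^\circ$, and $P_e^\circ$ is the finitely generated $R^{\otimes e}$-module given by the sum of $e!$ permuted copies of $W^{\otimes e}$.

On matrices with entries in $K$, the functor $M$ is a subquotient of a direct sum of $e$th tensor power functors. So Schur--Weyl duality gives $M(R^n)\cong((K^n)^{\otimes e}\otimes M^\circ)_{S_e}$. Hence $M$ is zero, or has flat values, as soon as $M^\circ$ is zero, or flat.

The associated graded ring of $B\otimes R^{\otimes e}$ is a finitely generated commutative $B$-algebra. So $B\otimes R^{\otimes e}$ is left Noetherian when $B$ is a field, which gives (N). For (F), give $M^\circ$ the filtration defined by a finite set of generators. By generic freeness, the associated graded module becomes free after inverting some $b\neq0$. Its homogeneous parts are then flat, and so $M^\circ[1/b]$ is flat.
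\end{proof}

\subsection{Finite classical groups}
We follow the idea of Eggermont and Snowden \cite{ES} of treating the invariant form as an additional tensor. Over a finite field, a polynomial can test whether a map preserves that form.

\begin{proof}[Proof of Theorem~\ref{thm_finite}]
In the symplectic and orthogonal cases, put $R=F$ and let $\Omega_n=F^{2n}$ carry the standard alternating or split quadratic form $\omega$. In the remaining case, put $R=F\times F$ and let $\Omega_n=F^n\times F^n$ carry the quadratic form $\omega(x,y)=x^Ty$. Put $\Omega=\bigcup_n\Omega_n$, so that $E=K\otimes_F\Omega$.

Every $R$-linear map $\Omega_n\to\Omega$ that preserves $\omega$ is the restriction of an element of $G$. In the first two cases, this is Witt's theorem. In the third, such a map is a pair of $N\times n$ matrices $(A,B)$ with $B^TA=I_n$, where we may take $N>n$. Complete $A$ to a matrix $g$ by appending a basis of $\ker B^T$, scaled so that $\det g=1$. Then the first $n$ columns of $g^{-T}$ form $B$.

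Take $k=K$ and let $\cC$ be the category of free $R$-modules of finite rank. Let $P$ be a finite direct sum of functors $V\mapsto(K\otimes_FV)^{\otimes e}$. Let $W(V)$ be the scalar extension to $K$ of the dual of the space of alternating, respectively quadratic, forms on the $F$-vector space $V$. By Theorem~\ref{thm_one}, the functor $W\oplus P$ is topologically Noetherian.

For a $G$-stable closed subset $X\subseteq P(\Omega)^*$, let $\fa_X(V)$ consist of all $f\in\Sym(W(V)\oplus P(V))$ such that $\varphi f$ vanishes on $\{\omega\}\times X$ for every $R$-linear $\varphi\colon V\to\Omega$. This defines a radical ideal. The space $\Omega_n$ carries only finitely many forms over $F$. So some $\chi_n\in\Sym(W(\Omega_n))$ takes the value $1$ at $\omega$ and the value $0$ at all the others.

By the extension property above, $f\in\Sym(P(\Omega_n))$ vanishes on $X$ if and only if $\chi_nf\in\fa_X$. So the order-reversing map $X\mapsto\fa_X$ is injective, and $P(\Omega)^*$ is $G$-Noetherian. Lemma~\ref{lm_spaces}(b) finishes the proof.
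\end{proof}

\section{Further questions}

\subsection*{A criterion for a single functor}
Part (a) of the Main Theorem requires the linear conditions for a functor and for finitely generated pieces of its iterated differences. Is every linearly Noetherian polynomial functor on a category with diagonals topologically Noetherian, with no assumption on its differences? By Proposition~\ref{prop_converse}, this would give an exact criterion for each individual functor with finitely generated values.

\subsection*{Partially defined sums}
Theorem~\ref{thm_finite} concerns limits of classical groups along the standard embeddings. We have not recovered Bik's theorem \cite{Bik} for the other diagonal limits. Two embeddings of a Lie algebra into such a limit can be added when their images commute, but not in general. Is there a version of the Main Theorem for categories in which morphisms can only partially be added?

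\begin{thebibliography}{CDDEF}

\bibitem[ASZ]{ASZ} M. Artin, L. W. Small, J. J. Zhang, \emph{Generic flatness for strongly Noetherian algebras}, J. Algebra 221 (1999), 579--610.

\bibitem[Bik]{Bik} A. Bik, \emph{Noetherianity up to conjugation of locally diagonal inverse limits}, Linear Algebra Appl. 582 (2019).

\bibitem[BDD]{BDD} A. Bik, A. Danelon, J. Draisma, \emph{Topological Noetherianity of polynomial functors II: base rings with Noetherian spectrum}, arXiv:2011.12739.

\bibitem[BDR]{BDR} A. Blatter, J. Draisma, F. Rupniewski, \emph{A tensor restriction theorem over finite fields}, arXiv:2211.12319.

\bibitem[CDDEF]{CDDEF} C. H. Chiu, A. Danelon, J. Draisma, R. H. Eggermont, A. Farooq, \emph{Sym-Noetherianity for powers of GL-varieties}, Algebra Number Theory 19 (2025), 2091--2118.

\bibitem[Da]{Da} A. Danelon, \emph{Topological noetherianity for powers of algebraic representations}, arXiv:2601.23186.

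\bibitem[DT]{DT} A. Djament, A. Touz\'e, \emph{Sur la noeth\'erianit\'e locale des foncteurs polynomiaux}, arXiv:2211.16134.

\bibitem[Dr]{Dr} J. Draisma, \emph{Topological Noetherianity of polynomial functors}, J. Amer. Math. Soc. 32 (2019), 691--707.

\bibitem[ES]{ES} R. H. Eggermont, A. Snowden, \emph{Topological noetherianity for algebraic representations of infinite rank classical groups}, arXiv:1708.06420.

\bibitem[EM]{EM} S. Eilenberg, S. Mac Lane, \emph{On the groups $H(\Pi,n)$, II}, Ann. of Math. 60 (1954), 49--139.

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Graduate Texts in Mathematics 150, Springer, 1995.

\bibitem[ESS]{ESS} D. Erman, S. V Sam, A. Snowden, \emph{Big polynomial rings and Stillman's conjecture}, arXiv:1801.09852.

\bibitem[Ga]{Ga} K. Ganapathy, \emph{Non-noetherian GL-algebras in characteristic two}, preprint, 2024.

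\bibitem[HPV]{HPV} M. Hartl, T. Pirashvili, C. Vespa, \emph{Polynomial functors from algebras over a set-operad and nonlinear Mackey functors}, Int. Math. Res. Not. (2015).

\bibitem[KL]{KL} T. Kaufman, S. Lovett, \emph{Worst case to average case reductions for polynomials}, Proceedings of FOCS 2008.

\bibitem[KRS]{KRS} D. S. Keeler, D. Rogalski, J. T. Stafford, \emph{Na\"ive noncommutative blowing up}, arXiv:math/0306244.

\bibitem[Ko]{Ko} E. R. Kolchin, \emph{Algebraic groups and algebraic dependence}, Amer. J. Math. 90 (1968), 1151--1164.

\bibitem[La]{La} D. Lazard, \emph{Autour de la platitude}, Bull. Soc. Math. France 97 (1969), 81--128.

\bibitem[Ta]{Ta} M. Takeuchi, \emph{A Hopf algebraic approach to the Picard--Vessiot theory}, J. Algebra 122 (1989), 481--509.

\end{thebibliography}
\end{document}
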